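\documentclass[12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bX}{\mathbf{X}}
\DeclareMathOperator{\rem}{rem}
\numberwithin{equation}{section}

\title{Quadratic residue codes beyond the square-root bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The classical square-root bound states that the binary quadratic residue code of prime length $p$ has minimum distance at least $\sqrt p$. In this paper, building on a recent breakthrough of Cochrane, we show that the minimum distance is at least $p^{2/3-o(1)}$. More generally, we prove that a nonconstant squarefree polynomial of degree at most $p^{2/3-\varepsilon}$ takes values outside any given proper multiplicative subgroup at $p^{1-o(1)}$ points of $\F_p$. In particular, for large $p$, every hyperelliptic curve over $\F_p$ of genus at most $p^{2/3-\varepsilon}$ has a rational point. Weil's bound and its refinements give such conclusions only when the degree or the genus is $O(\sqrt p)$.
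\end{abstract}

\maketitle

\section{Introduction}

In what follows, $p$ is an odd prime and $\F_p$ is the field of order $p$. We write $\cR_p$ for the set of nonzero squares in $\F_p$, $\cN_p$ for the set of nonsquares, and $\chi$ for the Legendre symbol. Binary words of length $p$ are identified with elements of $\F_2[x]/(x^p-1)$.

Quadratic residue codes are among the oldest algebraic codes, and they include the Hamming code of length $7$ and the binary Golay code. Let $p\equiv\pm1\pmod 8$, and let $\alpha$ be a primitive $p$-th root of unity in $\overline{\F}_2$. The \emph{binary quadratic residue code} $\mathcal{Q}_p$ consists of the words $c(x)$ such that $c(\alpha^i)=0$ for all $i\in\cR_p$. Its dimension is $(p+1)/2$. The basic result on its minimum distance $d_p$ goes back to the 1960s.

\begin{theorem}[{Square-root bound \cite[Ch.~16]{MS}}]\label{thm:sqrt}
We have $d_p\ge\sqrt p$.
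\end{theorem}

Numerical data suggest that $d_p$ is much larger. In the other direction, Voloch showed that $d_p=O(p/\log\log p)$ for infinitely many $p$. We refer to Gaborit and Lebacque \cite[Section 1.2]{GL} for a recent account. To our knowledge, Theorem~\ref{thm:sqrt} has never been improved by more than a constant factor, and both parts of the following problem have remained open.

\begin{problem}\label{prob:code}
Does $d_p/\sqrt p$ tend to infinity? Is there a constant $\delta>0$ such that $d_p\ge p^{1/2+\delta}$ for all large $p$?
\end{problem}

Problem~\ref{prob:code} is closely tied to character sums and hyperelliptic curves, as shown by Helleseth \cite{H92}, Helleseth and Voloch \cite{HV}, Bazzi and Mitter \cite{BM}, and Joyner \cite{J08}. If $S$ is the support of a word in $\mathcal{Q}_p$, then the polynomial $\prod_{s\in S}(X-s)$ has constant Legendre symbol outside $S$. The standard tool for excluding such polynomials is the following theorem.

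\begin{theorem}[{Weil; see \cite[Theorem 5.41]{LN}}]\label{thm:weil}
If $g\in\F_p[X]$ is squarefree of degree $n\ge1$, then
\[
\Big|\sum_{x\in\F_p}\chi(g(x))\Big|\le(n-1)\sqrt p.
\]
\end{theorem}

This bound is trivial once $n\ge\sqrt p+1$. Using Stepanov's method \cite{S69}, Korobov \cite{Ko}, Stark \cite{St}, and Mit'kin \cite{Mi} sharpened it over prime fields, which extends the useful range to about $n\le\sqrt{2p}$. Improving on the trivial estimate for larger degrees is a long-standing problem; see the introduction of \cite{J08}. Its most basic form is the following.

\begin{problem}\label{prob:curve}
Is there a constant $\delta>0$ such that, for all large $p$, every nonconstant squarefree $g\in\F_p[X]$ of degree at most $p^{1/2+\delta}$ takes a nonsquare value on $\F_p$?
\end{problem}

There has recently been much progress on a different square-root barrier, concerning sumsets contained in a proper subgroup $G$ of $\F_p^*$. Hanson and Petridis \cite{HP} introduced an auxiliary polynomial which shows that $A+B\subseteq G$ implies $|A||B|\le|G|$. Kalmynin \cite{Ka} analyzed the case of equality to prove S\'ark\"ozy's conjecture on $\cR_p$, and Kim, Yip, and Yoo \cite{KYY} established multiplicative analogues; see also \cite{CYY}. Very recently, Cochrane obtained a power saving.

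\begin{theorem}[{Cochrane \cite[Proposition 1.3]{C26}}]\label{thm:cochrane}
Let $G$ be a proper subgroup of $\F_p^*$. If $A,B\subseteq\F_p$ and $A+B\subseteq G\cup\{0\}$, then $\min\{|A|,|B|\}<10|G|^{2/5}$.
\end{theorem}

Theorem~\ref{thm:cochrane} concerns a linear polynomial on small sets, whereas Problems~\ref{prob:code} and~\ref{prob:curve} concern a polynomial of large degree on the whole field.

\smallskip

Our first main result answers Problem~\ref{prob:code} affirmatively, with any $\delta<1/6$. It also covers the double circulant code
\[
\mathcal{D}_p=\big\{(c,c\eta):c\in\F_2[x]/(x^p-1)\big\},\qquad\text{where }\eta(x)=\sum_{j\in\cN_p}x^j.
\]
For codes of this type, Helleseth and Voloch \cite{HV} obtained a lower bound of about $2\sqrt p$.

\begin{theorem}\label{thm:codes}
There is an absolute constant $C>0$ such that the following hold.
\begin{enumerate}
\item For every prime $p\equiv\pm1\pmod8$, we have
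\[
d_p\ge p^{2/3}\exp\big(-C\sqrt{\log p}\big).
\]
\item For every odd prime $p$, the minimum distance of $\mathcal{D}_p$ satisfies the same bound.
\end{enumerate}
\end{theorem}

We deduce Theorem~\ref{thm:codes} from our second main result, which answers Problem~\ref{prob:curve} and applies to all proper subgroups.

\begin{theorem}\label{thm:values}
There is an absolute constant $C>0$ with the following property. Let $G$ be a proper subgroup of $\F_p^*$, and let $g\in\F_p[X]$ be squarefree of degree $n$, where
\[
1\le n\le p^{2/3}\exp\big(-C\sqrt{\log p}\big).
\]
Then
\[
\#\big\{x\in\F_p:g(x)\notin G\cup\{0\}\big\}\ge p\exp\Big(-C\sqrt{\log(2+n/\sqrt p)}\Big).
\]
\end{theorem}

Take $G=\cR_p$ and apply the theorem to $g$ and to $\xi g$, where $\xi\in\cN_p$. We see that $\chi(g(x))$ takes each of the values $\pm1$ at least as often as stated. This gives the following corollary.

\begin{corollary}\label{cor:curves}
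Fix $\varepsilon>0$ and $A>0$, and let $p$ be sufficiently large.
\begin{enumerate}
\item Every hyperelliptic curve $y^2=g(x)$ over $\F_p$ of genus at most $p^{2/3-\varepsilon}$ has at least $p^{1-\varepsilon}$ rational points.
\item There is $c(A)>0$ such that $|\sum_{x\in\F_p}\chi(g(x))|\le(1-c(A))p$ for every nonconstant squarefree $g\in\F_p[X]$ of degree at most $A\sqrt p$.
\end{enumerate}
\end{corollary}

The restriction to prime fields, and some restriction on the degree, are both needed:
\begin{itemize}
\item Over $\F_q$ with $q=p^2$, the squarefree polynomial $X^p+X$ has degree $\sqrt q$ and all its values are squares. Likewise, the square-root bound is attained by the generalized quadratic residue codes of square length \cite{vLM}.
\item By the pigeonhole principle, there are two distinct monic irreducible polynomials of degree $O(p/\log p)$ with the same nonzero Legendre symbol at each point of $\F_p$. Their product maps $\F_p$ into $\cR_p$.
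\end{itemize}
We do not expect the exponent $2/3$ to be optimal. Our results do not decide whether some subsequence of the codes $\mathcal{Q}_p$ is asymptotically good, and they do not give a bound $o(p)$ for character sums beyond Weil's range.

The proof uses logarithmic differentiation, as does \cite{KYY}. There, comparing the zeros of a Hanson--Petridis polynomial with its degree yields an exact identity. Logarithmic differentiation then leads to a relation between rational functions of small degree, which turns out to be impossible. Working far from any extremal case, we rely on several ideas of Cochrane \cite{C26}. He multiplies two Taylor expansions, uses multipliers whose span grows slowly under differentiation, and forces the auxiliary polynomial to vanish identically, following \cite{CCS}. Our Proposition~\ref{prop:construct}, Lemmas~\ref{lem:transfer} and~\ref{lem:wronskian}, and Claims~\ref{cl:many} and~\ref{cl:small} are adaptations of steps in his argument.

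The new ingredients are as follows. We work with any number $r$ of copies of a polynomial of large degree, on the curve
\[
X_i^p-X_i=c_iz\qquad(1\le i\le r),
\]
where $c_1,\dots,c_r$ are independent transcendentals. For this choice, a root of the first copy that is not in $\F_p$ lies over a generic point for the other $r-1$ copies. This gives a descent from $r$ to $r-1$ (Proposition~\ref{prop:descent}). Two copies would yield the exponent $3/5$, and letting $r$ grow yields $2/3$. The proofs below do not use any of the theorems quoted above.

\subsection*{Organization of the paper}
In Section~\ref{sec:HP}, we construct the auxiliary polynomial and extract a differential relation from it. In Section~\ref{sec:values}, we rule out this relation and prove Theorem~\ref{thm:values}. Theorem~\ref{thm:codes} is deduced in Section~\ref{sec:codes}.

\section{A multivariable analogue of Hanson--Petridis polynomials}\label{sec:HP}

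Fix a prime $p\ge5$, a squarefree polynomial $f\in\F_p[X]$ of degree $k\ge1$, and an integer $t$ with
\[
p/4\le t\le p/2.
\]
Roots of $f$ are taken in $\overline{\F}_p$. Let $r\ge1$, let $c_1,\dots,c_r,z$ and $\bX=(X_1,\dots,X_r)$ be indeterminates, and put
\[
L=\overline{\F}_p(c_1,\dots,c_r),\qquad K=L(z).
\]
For $R\in K[\bX]$, write $\deg_{\bX}R=\max_i\deg_{X_i}R$. Define
\[
\Pi=\prod_{i=1}^rf(X_i),\qquad\Phi=\Pi^{-t},\qquad w_i=X_i^p-X_i-c_iz,\qquad D=\sum_{i=1}^rc_i\frac{\partial}{\partial X_i}-\frac{\partial}{\partial z}.
\]
Let $I_r$ be the ideal of $K[\bX,\Pi^{-1}]$ generated by $w_1,\dots,w_r$. Since $Dw_i=0$, we have $DI_r\subseteq I_r$.

Every $R\in K[\bX]$ is congruent modulo $w_1,\dots,w_r$ to a unique polynomial $\rem(R)$ with $\deg_{\bX}\rem(R)<p$. It is found by repeatedly replacing $X_i^p$ with $X_i+c_iz$, and it depends $K$-linearly on $R$. Since $f(X_i)$ and $w_i$ are coprime in $K[X_i]$, the polynomial $\Pi$ is invertible modulo $w_1,\dots,w_r$. Thus $R\in I_r$ if and only if $\rem(R)=0$.

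If $R\in L[z,\bX]$, then the replacements take place in $L[z,\bX]$, so $R-\rem(R)\in\sum_iw_iL[z,\bX]$. They do not increase the weighted degree in which $z$ has weight $p$ and each $X_i$ has weight $1$. Hence
\begin{equation}\label{eq:rem}
\deg_z\rem(R)\le\deg_zR+\frac{r\deg_{\bX}R}{p}.
\end{equation}

For a root $\beta$ of $f$, let $v_\beta$ denote the order of vanishing along $X_1=\beta$ on $K(\bX)$. The derivation $D$ preserves the valuation ring of $v_\beta$, and $D(X_1-\beta)=c_1$. Therefore, for nonzero $R\in K(\bX)$,
\begin{equation}\label{eq:val}
v_\beta(DR)=v_\beta(R)-1\qquad\text{whenever }p\nmid v_\beta(R).
\end{equation}

For integers $e\ge k$ and $J\ge0$, let $\cV_r(e,J)$ be the $K$-span of the functions
\begin{equation}\label{eq:gens}
X_1^{a_1}\cdots X_r^{a_r}D^j\Phi\qquad(0\le a_i<e,\quad0\le j\le J).
\end{equation}
These functions do not involve $z$, so their span over $L$ has the same dimension. A \emph{relation of type $(r,e,J)$} is a nonzero element of $\cV_r(e,J)\cap I_r$.

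\begin{lemma}\label{lem:basic}
Let $e\ge k$ and $J\ge0$.
\begin{enumerate}
\item If $F\in\cV_r(e,J)$, then $DF\in\cV_r(e,J+1)$, and $\Pi^{t+J}F$ is a polynomial in $\bX$ with $\deg_{\bX}(\Pi^{t+J}F)<e+kJ$.
\item For each $j\ge1$, we have $\Pi D^j\Phi=\sum_{l<j}A_lD^l\Phi$ for some $A_l\in L[\bX]$ with $\deg_{\bX}A_l\le k$.
\item We have $\dim\cV_r(e,J)\le e^{r-1}(e+rkJ)$.
\item If $e\le p/2$ and there is a relation of type $(r,e,J)$, then $kJ>p/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The derivation $D$ does not increase $\deg_{\bX}$, and
\[
D(\Pi^{-t-j}R)=\Pi^{-t-j-1}\big(\Pi\,DR-(t+j)R\,D\Pi\big).
\]
By induction, $\Pi^{t+j}D^j\Phi\in L[\bX]$ has degree at most $kj$ in each variable. This proves (1). For (2), apply $D^{j-1}$ to the identity $\Pi\,D\Phi=-t(D\Pi)\Phi$.

For $j\ge1$, the map $Q\mapsto QD^j\Phi$ sends the polynomials with $\deg_{\bX}Q<e$ onto $\cV_r(e,j)/\cV_r(e,j-1)$. By (2), it kills the multiples of $\Pi$. So this quotient has dimension at most $e^r-(e-k)^r\le rke^{r-1}$, and (3) follows.

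Finally, if $F$ is a relation, then $\Pi^{t+J}F$ is a nonzero polynomial with zero remainder. By (1), this forces $e+kJ>p$, which gives (4).
\end{proof}

We now show that if $f^t$ equals $1$ on most of $\F_p$, then there is a relation whose order $J$ is not much larger than $k$.

\begin{proposition}\label{prop:construct}
Let $E=\{a\in\F_p:f(a)^t\ne1\}$ and $J=2^{r+1}rk$. Suppose that $e$ is an integer with
\begin{equation}\label{eq:hyp}
k\le e\le\frac p{16r},\qquad J\le\frac p{16},\qquad4rkJ^2\le pe,\qquad|E|\le\frac e2.
\end{equation}
Then there is a relation of type $(r,2e,J)$.
\end{proposition}

\begin{proof}
Put $Y_i=X_i+c_iz$, and define
\[
\Omega=\prod_{i=1}^r\prod_{a\in E}(Y_i-a),\qquad T=\sum_{j=0}^{J-1}\frac{z^j}{j!}D^j\Phi.
\]
Note that $\Pi^{t+J}T\in L[z,\bX]$. Let $\mathfrak a$ be the ideal of $L[z,\bX]$ generated by $z^J,w_1,\dots,w_r$.

\begin{claim}\label{cl:zeros}
We have $\Omega\,\Pi^{t+J}(1-T)\in\mathfrak a$.
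\end{claim}

\begin{poc}
Since $J<p$, the sum $T$ is the Taylor expansion of $\prod_if(Y_i)^{-t}$ modulo $z^J$. Thus, in $L[z,\bX]$,
\begin{equation}\label{eq:taylor}
\Pi^{t+J}T\prod_{i=1}^rf(Y_i)^t\equiv\Pi^{t+J}\pmod{z^J}.
\end{equation}
The polynomial $(f(Y)^t-1)\prod_{a\in E}(Y-a)$ vanishes on $\F_p$, so it is a multiple of $Y^p-Y$. Also, $Y_i^p-Y_i=w_i+c_i^pz^p\in\mathfrak a$. It follows that $\Omega\prod_if(Y_i)^t\equiv\Omega\pmod{\mathfrak a}$. Multiplying \eqref{eq:taylor} by $\Omega$ proves the claim.
\end{poc}

Let $Q_0\in L[z,\bX]$ satisfy $\deg_zQ_0<J$ and $\deg_{\bX}Q_0<e-|E|$. Such polynomials form an $L$-vector space of dimension
\begin{equation}\label{eq:unknowns}
J(e-|E|)^r\ge J(e/2)^r=2rke^r.
\end{equation}
Let $Q$ and $P$ be obtained from $\Omega Q_0$ and $\Omega Q_0T$, respectively, by deleting all terms divisible by $z^J$. Both depend linearly on $Q_0$. We have $\deg_{\bX}Q<e$, and the coefficient of each power of $z$ in $P$ is an $L$-linear combination of the functions \eqref{eq:gens} with $j<J$. Since $\Omega$ is not divisible by $z$, we have $Q\ne0$ whenever $Q_0\ne0$. By Claim~\ref{cl:zeros}, the auxiliary polynomial
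\[
\Theta=\rem\big(\Pi^{t+J}(Q-P)\big)
\]
is divisible by $z^J$.

Put $H=\lfloor r(e+kJ)/p\rfloor$. We require that
\begin{equation}\label{eq:top}
\deg_zQ\le J-1-rk,\qquad\deg_zP\le J-1-H.
\end{equation}
By Lemma~\ref{lem:basic}(3) and \eqref{eq:hyp}, the number of homogeneous linear conditions that this imposes on $Q_0$ is at most
\[
rke^r+He^{r-1}(e+rkJ)\le e^r\Big(rk+\frac{2r^2e}{p}+\frac{2r^2k^2J^2}{pe}\Big)\le e^r\Big(rk+\frac r8+\frac{rk}2\Big)<2rke^r.
\]
In view of \eqref{eq:unknowns}, we can choose $Q_0\ne0$ satisfying \eqref{eq:top}. Now
\[
\deg_{\bX}(\Pi^{t+J}Q)<e+k(t+J)\le kp,\qquad\deg_{\bX}(\Pi^{t+J}P)<e+kJ.
\]
Together with \eqref{eq:rem} and \eqref{eq:top}, these bounds give $\deg_z\Theta<J$. Hence $\Theta=0$, that is, $P-Q\in I_r$. Since $Q\ne0$ and $\deg_{\bX}Q<p$, we have $Q\notin I_r$, and so $P\ne0$.

We now take the logarithmic derivative of the congruence $P\equiv Q$. Set
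\[
F=Q\,DP-P\,DQ=Q\,D(P-Q)-(P-Q)\,DQ.
\]
Since $P\in\cV_r(e,J-1)$, the first expression shows that $F\in\cV_r(2e,J)$. The second shows that $F\in I_r$. It remains to check that $F=Q^2D(P/Q)$ is nonzero.

The nonzero polynomial $Q\cdot\Pi^{t+J}P$ has degree less than $2e+kJ$ in $X_1$. So for some root $\beta$ of $f$, both $v_\beta(Q)$ and $v_\beta(\Pi^{t+J}P)$ lie between $0$ and $J+2e$. As $v_\beta(\Pi)=1$, we get
\[
-p<-t-2J-2e\le v_\beta(P/Q)\le-t+2e<0.
\]
By \eqref{eq:val}, $D(P/Q)\ne0$, as required.
\end{proof}

\section{Proof of Theorem~\ref{thm:values}}\label{sec:values}

\subsection{Two lemmas on multiplicities}
The first lemma transfers cancellation along one of two crossing lines to a statement on the other. It is a local form of the interpolation argument in \cite[Section 4.2]{C26}.

\begin{lemma}\label{lem:transfer}
Let $\Lambda$ be a field of characteristic $p$, and let $t,m,N$ be positive integers with $N\le t$ and $t+m\le p$. Let $\Delta=\partial/\partial U+\partial/\partial V$, let $q_0,\dots,q_m\in\Lambda[[U,V]]$, and put
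\[
\Psi=\sum_{l=0}^mq_l\,\Delta^l(UV)^{-t}.
\]
If the power series $(UV)^{t+m}\Psi$ is divisible by $U^{2N}$, then $q_m(U,0)$ is divisible by $U^N$.
\end{lemma}

\begin{proof}
Put $\gamma_i=\binom{t+i-1}{i}$ for $i\ge0$, and $\gamma_i=0$ for $i<0$. Then
\[
\Delta^l(UV)^{-t}=(-1)^ll!\sum_{i+j=l}\gamma_i\gamma_jU^{-t-i}V^{-t-j}.
\]
Fix $0\le s<N$. The homogeneous part of $\Psi$ of degree $-2t-m+s$ is a linear combination of the functions $U^aV^b\Delta^l(UV)^{-t}$ with $a,b\ge0$ and $a+b=s-m+l\le s$. We can write it as
\[
\sum_{\nu=0}^{m+s}\psi_\nu U^{-t-m+\nu}V^{-t+s-\nu}.
\]
The coefficient of the $\nu$-th monomial in $U^aV^b\Delta^l(UV)^{-t}$ is
\begin{equation}\label{eq:contribution}
(-1)^ll!\,\gamma_{m-\nu+a}\,\gamma_{\nu-s+b}.
\end{equation}
For $\nu=m+s$, only $(a,b,l)=(s,0,m)$ contributes. Since $m!\gamma_m=t(t+1)\cdots(t+m-1)$ is nonzero in $\Lambda$, the number $\psi_{m+s}$ is a nonzero multiple of the coefficient of $U^s$ in $q_m(U,0)$. It therefore suffices to show that $\psi_{m+s}=0$. By hypothesis, $\psi_\nu=0$ for $\nu\le2s$, so we may assume that $m>s$.

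For integers $0\le x\le m+s$ and $0\le i\le s$, we have
\[
\gamma_{x-i}=\theta(x)\prod_{j=0}^{i-1}(x-j)\prod_{j=i+1}^{s}(t+x-j),\qquad\text{where }\theta(x)=\frac{(t+x-s-1)!}{(t-1)!\,x!}.
\]
Both sides vanish if $x<i$. All three factorials have arguments in $[0,p-1]$, so $\theta(x)\ne0$ in $\Lambda$. Thus $\gamma_{x-i}/\theta(x)$ is given by a polynomial of degree $s$ in $x$. Apply this to \eqref{eq:contribution} with $(x,i)=(m+s-\nu,s-a)$ and with $(x,i)=(\nu,s-b)$. We obtain
\[
\psi_\nu=\theta(m+s-\nu)\,\theta(\nu)\,\rho(\nu)\qquad(0\le\nu\le m+s)
\]
for a polynomial $\rho$ over $\Lambda$ of degree at most $2s$. It vanishes at $0,1,\dots,2s$, and these are distinct in $\Lambda$ because $2s<m+s<p$. Hence $\rho=0$ and $\psi_{m+s}=0$.
\end{proof}

The second lemma is a Wronskian estimate of the kind proved by Guruswami and Kopparty \cite{GK} and used in \cite[Section 4.3]{C26}.

\begin{lemma}\label{lem:wronskian}
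Let $\Lambda$ be a field of characteristic $p$, and let $S\in\Lambda[X,Y]$ be nonzero, with $\deg_XS\le d<p$ and $\deg_YS\le h$. Let $h\le N\le p$. If $(X-\beta)^N$ divides $S(X,X^p)$ for every $\beta$ in a finite set $B\subseteq\Lambda$, then
\[
(|B|-h)(N-h)\le(h+1)d.
\]
\end{lemma}

\begin{proof}
The coefficients of $S$ as a polynomial in $Y$ span a subspace of $\Lambda[X]$ of dimension $b\le h+1$. Choose a basis $s_1,\dots,s_b$ of monic polynomials with distinct degrees $d_1,\dots,d_b$, and let $W=\det(s_j^{(i-1)})_{1\le i,j\le b}$. The coefficient of $X^{\sum_jd_j-\binom b2}$ in $W$ is the Vandermonde determinant of $d_1,\dots,d_b$. It is nonzero because $d<p$. Thus $W\ne0$, and clearly $\deg W\le(h+1)d$.

For $\beta\in B$, we have $X^p-\beta^p=(X-\beta)^p$, so $(X-\beta)^N$ divides $S(X,\beta^p)$. The polynomial $S(X,\beta^p)$ is nonzero for all but at most $h$ values of $\beta$. When it is nonzero, we may take it as the first element of a new basis, which changes $W$ only by a nonzero scalar. Then $(X-\beta)^{N-h}$ divides the first column, and hence divides $W$. Counting the zeros of $W$ proves the lemma.
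\end{proof}

\subsection{Removing a variable}
We return to the setting of Section~\ref{sec:HP}. The next proposition is the heart of the proof. It removes one variable from a relation while reducing its order by a factor of roughly $p/e$.

\begin{proposition}\label{prop:descent}
Suppose that at least $k/2$ roots of $f$ lie outside $\F_p$. Let $r\ge2$, and suppose that
\[
k\le e\le4^{-r-5}p,\qquad J\le4^{-r-5}p.
\]
If there is a relation of type $(r,e,J)$, then there is a relation of type $(r-1,2e,J_0)$ for some $J_0\le4^{r+5}eJ/p$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:basic}(4), we have $kJ>p/2\ge e$. Put
\[
h=\lfloor4^{r+2}kJ/p\rfloor,\qquad N=\lceil26he/k\rceil.
\]
The hypotheses give
\begin{equation}\label{eq:hN}
1\le h\le k/4,\qquad2N\le54he/k\le4^{r+5}eJ/p\le J.
\end{equation}
Let $\kappa$ be the dimension of $\cV_r(2e,2J)\cap I_r$ over $K$.

\begin{claim}\label{cl:many}
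We have $\kappa\ge kJe^{r-1}/2$.
\end{claim}

\begin{poc}
Let $F$ be a relation of type $(r,e,J)$. The nonzero polynomial $\Pi^{t+J}F$ has degree less than $2kJ$ in $X_1$. So more than $k/2$ roots $\beta$ of $f$ satisfy $v_\beta(\Pi^{t+J}F)<4J$. Call these roots good. For a good root, we have $-t-J\le v_\beta(F)<-t+3J$. Since $3J\le t$ and $t+2J<p$, equation \eqref{eq:val} gives
\begin{equation}\label{eq:orders}
v_\beta(D^jF)=v_\beta(F)-j\qquad(0\le j\le J).
\end{equation}
The functions
\[
X_1^{a_1}\cdots X_r^{a_r}D^jF\qquad(0\le a_1\le k/2,\quad0\le a_2,\dots,a_r<e,\quad0\le j\le J)
\]
lie in $\cV_r(2e,2J)\cap I_r$, and it suffices to show that they are linearly independent. Suppose that $\sum_{j\le l}A_jD^jF=0$, where $A_j\in K[\bX]$, $A_l\ne0$, and $\deg_{X_1}A_l\le k/2$. There is a good root $\beta$ with $v_\beta(A_l)=0$. By \eqref{eq:orders}, the term with $j=l$ has smaller order along $X_1=\beta$ than every other term, a contradiction.
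\end{poc}

\begin{claim}\label{cl:small}
There is a nonzero element of $I_r$ of the form
\begin{equation}\label{eq:F}
F=\sum_{j=0}^mQ_jD^j\Phi,\qquad Q_j\in L[z,\bX],\quad\deg_zQ_j\le h,\quad\deg_{\bX}Q_j<2e,
\end{equation}
where $1\le m\le2J$ and $\Pi$ does not divide $Q_m$.
\end{claim}

\begin{poc}
Choose a basis $\Gamma_1,\dots,\Gamma_M$ of $\cV_r(2e,2J)$ from among its generators \eqref{eq:gens}. By Lemma~\ref{lem:basic}(3) and Claim~\ref{cl:many},
\[
M\le(2e)^{r-1}(2e+2rkJ)\le2^r(r+1)kJe^{r-1}\le2^{r+1}(r+1)\kappa.
\]
Form the $p^r\times M$ matrix whose $\mu$-th column lists the coefficients of $\rem(\Pi^{t+2J}\Gamma_\mu)$ as a polynomial in $\bX$. A vector $(y_\mu)\in K^M$ is in its kernel exactly when $\sum_\mu y_\mu\Gamma_\mu\in I_r$, so its rank is $M-\kappa$. By \eqref{eq:rem}, its entries are polynomials in $L[z]$ of degree at most $H=4rkJ/p$. Since $r(r+1)\le2^{r+1}$, we have
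\[
MH\le4^{r+2}\kappa kJ/p<\kappa(h+1).
\]
We look for a kernel vector with $y_\mu\in L[z]$ and $\deg y_\mu\le h$. It suffices to use $M-\kappa$ rows that span the row space. These impose at most $(M-\kappa)(h+1+H)<M(h+1)$ linear conditions over $L$ on $M(h+1)$ unknowns. A nonzero solution gives a nonzero $F\in I_r$ of the form \eqref{eq:F} with $m\le2J$.

Choose a representation \eqref{eq:F} of $F$ with $m$ minimal. Lemma~\ref{lem:basic}(4) shows that $m\ge1$. If $\Pi$ divided $Q_m$, then Lemma~\ref{lem:basic}(2) would give a representation with smaller $m$ and the same degree bounds.
\end{poc}

Fix $F$ as in Claim~\ref{cl:small}. Up to a constant, $\Pi$ is a product of distinct linear factors. After permuting the pairs $(X_i,c_i)$, we may therefore assume that $Q_m|_{X_2=\beta'}\ne0$ for some root $\beta'$ of $f$. We use a tilde to denote the substitution $z=(X_1^p-X_1)/c_1$, and we put
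\[
\widetilde F=\sum_{j=0}^m\widetilde Q_jD^j\Phi,\qquad R=\Pi^{t+m}\widetilde F\in L[\bX].
\]
Let $B$ be the set of roots of $f$ outside $\F_p$.

\begin{claim}\label{cl:root}
There is $\beta\in B$ such that $(X_1-\beta)^{2N}$ does not divide $R$.
\end{claim}

\begin{poc}
Suppose not, and fix $\beta\in B$. Put $\Lambda=L(X_3,\dots,X_r)$, $U=(X_1-\beta)/c_1$, and $V=(X_2-\beta')/c_2$. Then $DU=DV=1$, and $D$ preserves the local ring of $\Lambda[U,V]$ at the origin. As $f$ is squarefree, $\Pi/(UV)$ is a unit in this ring. In particular, $\Phi=u\,(UV)^{-t}$ for a unit $u$. By the Leibniz rule,
\[
\widetilde F=\sum_{l=0}^mq_l\,\Delta^l(UV)^{-t},\qquad\text{where }q_l=\sum_{j=l}^m\binom jl\widetilde Q_j\,D^{j-l}u\in\Lambda[[U,V]].
\]
The series $(UV)^{t+m}\widetilde F$ is a unit multiple of $R$, so it is divisible by $U^{2N}$. We also have $N\le J\le t$ and $t+m\le t+2J\le p$. Since $q_m=u\widetilde Q_m$, Lemma~\ref{lem:transfer} shows that
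\begin{equation}\label{eq:divides}
(X_1-\beta)^N\quad\text{divides}\quad\widetilde Q_m|_{X_2=\beta'}.
\end{equation}

Regard $Q_m|_{X_2=\beta'}$ as a polynomial in $X_3,\dots,X_r$, and let $A(z,X_1)\in L[z,X_1]$ be one of its nonzero coefficients. Set
\[
S(X,Y)=A\big((Y-X)/c_1,\,X\big).
\]
Then $S\ne0$, $\deg_YS\le h$, and $\deg_XS\le2e+h\le3e<p$. By \eqref{eq:divides}, $(X-\beta)^N$ divides $S(X,X^p)$ for every $\beta\in B$. Lemma~\ref{lem:wronskian} now gives
\[
(|B|-h)(N-h)\le3e(h+1)\le6he.
\]
However, $|B|-h\ge k/4$ by \eqref{eq:hN}, and $N-h\ge25he/k$ because $e\ge k$. So the left side is at least $25he/4$, a contradiction.
\end{poc}

Fix $\beta$ as in Claim~\ref{cl:root}, and let $J_0=v_\beta(R)$. By \eqref{eq:hN}, we have $J_0<2N\le4^{r+5}eJ/p$. The Laurent expansion of $\widetilde F$ in $X_1-\beta$ begins with
\[
F_0\cdot(X_1-\beta)^{-t-m+J_0},\qquad0\ne F_0\in L(X_2,\dots,X_r).
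\]
We show that $F_0$ is the required relation. Put
\[
\Pi_0=\prod_{i=2}^rf(X_i),\qquad\Phi_0=\Pi_0^{-t},\qquad D_0=\sum_{i=2}^rc_i\frac{\partial}{\partial X_i},\qquad\zeta=\frac{\beta^p-\beta}{c_1}.
\]

First, we have
\[
D^j\Phi=\sum_{l=0}^j\binom jl\Big(c_1\frac{\partial}{\partial X_1}\Big)^{j-l}\big(f(X_1)^{-t}\big)\cdot D_0^l\Phi_0.
\]
For $j\le m$, the $l$-th term has order at least $-t-m+l$ along $X_1=\beta$. So only the terms with $l\le J_0$ contribute to $F_0$. Each $\widetilde Q_j$ has degree less than $2e$ in each of $X_2,\dots,X_r$. Hence $F_0$ lies in the $L$-span of
\begin{equation}\label{eq:gens0}
X_2^{a_2}\cdots X_r^{a_r}D_0^l\Phi_0\qquad(0\le a_i<2e,\quad0\le l\le J_0).
\end{equation}

Second, the polynomial $\Pi^{t+m}F\in L[z,\bX]$ has zero remainder, so it lies in $\sum_iw_iL[z,\bX]$. Since $\widetilde w_1=0$, it follows that $R$ lies in the ideal $\mathfrak b$ of $L[\bX]$ generated by
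\[
\widetilde w_i=X_i^p-X_i-\frac{c_i}{c_1}(X_1^p-X_1)\qquad(2\le i\le r).
\]
The quotient $L[\bX]/\mathfrak b$ is a free $L[X_1]$-module, so $R/(X_1-\beta)^{J_0}$ also lies in $\mathfrak b$. Setting $X_1=\beta$, we find that
\begin{equation}\label{eq:ideal0}
f'(\beta)^{t+m}\,\Pi_0^{t+m}F_0\in\sum_{i=2}^r(X_i^p-X_i-c_i\zeta)\,L[X_2,\dots,X_r],
\end{equation}
where $f'(\beta)\ne0$.

Finally, $\beta^p-\beta\ne0$ because $\beta\notin\F_p$. Thus $\zeta$ is transcendental over $\overline{\F}_p(c_2,\dots,c_r)$, and $L=\overline{\F}_p(c_2,\dots,c_r)(\zeta)$. In other words, $L$ is the field $K$ of Section~\ref{sec:HP} for the $r-1$ variables $X_2,\dots,X_r$, with $\zeta$ in the role of $z$. Under this identification, \eqref{eq:gens0} and \eqref{eq:ideal0} say that $F_0\in\cV_{r-1}(2e,J_0)\cap I_{r-1}$.
\end{proof}

\subsection{Completion of the proof}
Let $G$ and $g$ be as in Theorem~\ref{thm:values}. Put
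\[
k=2n,\qquad r=4+\Big\lceil\sqrt{\log_2(1+k^2/p)}\,\Big\rceil.
\]
We choose the absolute constant $C$ so large that the hypothesis on $n$ forces $p\ge5$, and that
\begin{equation}\label{eq:C}
2^{4r+15}\le\exp\Big(C\sqrt{\log(2+n/\sqrt p)}\Big)
\end{equation}
for all $n$ and $p$. Since $2+n/\sqrt p\le p$, the hypothesis on $n$ gives
\begin{equation}\label{eq:k}
2\le k\le2^{-4r-14}p^{2/3}.
\end{equation}
Suppose that the conclusion of the theorem fails. By \eqref{eq:C} and \eqref{eq:k},
\begin{equation}\label{eq:few}
\#\{x\in\F_p:g(x)\notin G\}\le2^{-4r-15}p+n\le2^{-4r-14}p.
\end{equation}

We first choose $t$ and $f$. Let $d\ge2$ be the index of $G$, and let $t=\lfloor d/2\rfloor|G|$. Then $y^t=1$ for all $y\in G$, and $p/4\le(p-1)/3\le t\le p/2$. Choose $a\in\F_p$ with $g(a)\ne0$. For $\xi\in\F_p^*$, the polynomial
\[
f(X)=g(a+\xi X^2)
\]
is squarefree of degree $k$, since its roots are $\pm\sqrt{(\omega-a)/\xi}$ with $g(\omega)=0$. If $\omega\notin\F_p$, then these two roots lie outside $\F_p$ for every $\xi$. If $\omega\in\F_p$, then they do so for exactly one of the two possible values of $\chi(\xi)$. We can thus choose $\xi$ so that at least $k/2$ roots of $f$ lie outside $\F_p$. By \eqref{eq:few}, the set $E=\{x\in\F_p:f(x)^t\ne1\}$ has at most $2^{-4r-13}p$ elements.

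Next, put $e=\lfloor2^{-4r-11}p\rfloor$ and $J=2^{r+1}rk$. Using \eqref{eq:k} and $2r\le2^r$, we obtain
\[
k\le2^{-4r-12}p\le e,\qquad J\le4^rk\le4^{-r-5}p,\qquad4rkJ^2\le2^{5r+1}k^3\le pe.
\]
Hence \eqref{eq:hyp} holds, and Proposition~\ref{prop:construct} gives a relation of type $(r,2e,J)$.

We now apply Proposition~\ref{prop:descent} a total of $r-1$ times. At each stage, the second entry of the type is at most $2^re\le2^{-3r-11}p$. The third entry is therefore multiplied by at most $4^{r+5}\cdot2^{-3r-11}<2^{-r}$, and the hypotheses of the proposition remain valid. We arrive at a relation of type $(1,2^re,J_0)$ with $J_0\le2^{-r(r-1)}J$. By Lemma~\ref{lem:basic}(4),
\[
\frac p2<kJ_0\le2^{-r(r-1)}4^rk^2.
\]
Since $r\ge4$, it follows that
\[
\frac{k^2}p>2^{r^2-3r-1}\ge2^{(r-4)^2}\ge1+\frac{k^2}p,
\]
which is absurd. This proves Theorem~\ref{thm:values}. \qed

\section{Proof of Theorem~\ref{thm:codes}}\label{sec:codes}

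The passage from codewords to polynomials is well known \cite{H92,HV,BM,J08}, and we include the short argument for completeness. Let $C$ be the constant chosen in Section~\ref{sec:values}. For a nonempty set $S\subseteq\F_p$, put
\[
c_S(x)=\sum_{s\in S}x^s\in\F_2[x]/(x^p-1),\qquad g_S(X)=\prod_{s\in S}(X-s)\in\F_p[X].
\]
Let $b_a\in\F_2$ be the coefficient of $x^a$ in $c_S\eta$. It is the parity of the number of $s\in S$ with $a-s\in\cN_p$. Hence
\begin{equation}\label{eq:parity}
\chi(g_S(a))=(-1)^{b_a}\qquad(a\in\F_p\setminus S).
\end{equation}

\medskip
(1) Suppose that $c_S\in\mathcal{Q}_p$. Since $2\in\cR_p$, we have $\eta(\alpha)^2=\eta(\alpha^2)=\eta(\alpha)$, so $\eta(\alpha)\in\F_2$. Put $\tau=1+\eta(\alpha)$. For $i\in\cN_p$, we have
\[
\eta(\alpha^i)=\sum_{j\in\cR_p}\alpha^j=\tau.
\]
Therefore $c_S\cdot(\eta+\tau)$ vanishes at $\alpha^i$ for every $i\in\F_p^*$, and so it equals $0$ or $1+x+\dots+x^{p-1}$. For $a\notin S$, its coefficient of $x^a$ is $b_a$. By \eqref{eq:parity}, $\chi(g_S(a))$ is constant on $\F_p\setminus S$.

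Thus, for a suitable $\xi\in\F_p^*$, the squarefree polynomial $\xi g_S$ maps $\F_p$ into $\cR_p\cup\{0\}$. Theorem~\ref{thm:values} with $G=\cR_p$ forces $|S|>p^{2/3}\exp(-C\sqrt{\log p})$.

\medskip
(2) Every nonzero word of $\mathcal{D}_p$ has the form $(c_S,c_S\eta)$ with $S$ nonempty. We may assume that $|S|\le p^{2/3}\exp(-C\sqrt{\log p})$, since otherwise $c_S$ already has the required weight. By Theorem~\ref{thm:values}, we have $g_S(a)\in\cN_p$ for at least $p\exp(-C\sqrt{\log p})$ elements $a\in\F_p$. By \eqref{eq:parity}, each of them gives a nonzero coordinate of $c_S\eta$. This proves (2). \qed

\end{document}
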